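\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\rd}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\sD}{\mathsf D}
\newcommand{\sC}{\mathsf C}
\newcommand{\fc}{\mathfrak c}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The quasilinear limit]{The quasilinear limit of the Vlasov--Poisson system\\ in a weakly collisional regime}
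\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Vlasov--Poisson system for a cold plasma and a warm beam of density $\ep\ll1$ in a long periodic box. The beam undergoes weak collisions, mainly across its axis, and a velocity diffusion of size $\kappa\ep$ along it. We prove that for a wave spectrum of energy $O(\ep)$ with arbitrary phases, the solution converges on the time scale $\tau=\ep t$ to the solution of the quasilinear system
\[
\rd_\tau F=\rd_v\big((D+\kappa)\rd_vF\big),\qquad \rd_\tau D=\pi v^2D\,\rd_vF .
\]
The convergence holds for every $\kappa>0$ and on every bounded interval of $\tau$, so it covers the growth and the saturation of the bump-on-tail instability. As $\kappa\to0$ and then $\tau\to\infty$, the beam relaxes to the classical plateau.

To our knowledge this is the first derivation of quasilinear theory in which the waves are driven by the particles. The proof adapts the combination of hypocoercivity, commuting vector fields and density estimates that Chaturvedi, Luk and Nguyen developed for the stability of Maxwellians. The purely collisionless problem is not treated.
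\end{abstract}
\maketitle

\section{Introduction}

In this paper, we study the \textbf{bump-on-tail instability} in a plasma made of cold electrons, a dilute beam of warm electrons and a fixed neutralizing background. A beam particle has velocity $v$ along the axis of the beam and $u$ across it. All unknowns depend on the position only through $x=x_1+\vt x_2\in\T_L:=\R/2\pi L\mathbb Z$, so that waves propagate at a small angle to the axis. With $q:=1+\vt^2$, the equations are
\begin{subequations}\label{eq:VP}
\begin{gather}
\rd_tf+(v+\vt u)\rd_xf+E(\rd_v+\vt\rd_u)f=\nu\,\rd_u\big(A(u)(\rd_uf+uf)\big)+\kappa\ep\,\rd_v^2f,\label{eq:f}\\
\rd_tn+\rd_x(nV)=0,\qquad \rd_tV+V\rd_xV=qE,\label{eq:cold}\\
\rd_xE=q^{-1}(n-1)+\ep(\rho-1),\qquad \rho=\iint f\,dv\,du,\qquad \fint_{\T_L}E\,dx=0.\label{eq:Poisson}
\end{gather}
\end{subequations}
Here $f(t,x,v,u)\geq0$ describes the beam, whose mean density is $q\ep$. The cold electrons have density $n$ and speed $V$ in the variable $x$. The coefficient $A\geq1$ is smooth, and bounded together with its derivatives. When $\nu=\kappa=0$, \eqref{eq:VP} is the Vlasov--Poisson system for the sum of a monokinetic distribution and $q\ep f$. Collisions change the direction of a fast particle much more quickly than its speed. We use a strong form of this anisotropy, namely the \textbf{weakly collisional regime} $\ep\ll\nu\ll1$.

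The cold plasma carries waves of frequency $1$. The wave with wave number $k$ resonates with beam particles of velocity $1/k$, and it grows if the velocity distribution increases there. Vedenov, Velikhov and Sagdeev \cite{VVS} and Drummond and Pines \cite{DP} predicted that a broad spectrum of such waves diffuses the beam until the bump is flat. On the time scale $\tau=\ep t$, their \textbf{quasilinear theory} reads
\begin{equation}\label{eq:QL}
\rd_\tau F=\rd_v\big((D+\kappa)\rd_vF\big),\qquad \rd_\tau D=\pi v^2D\,\rd_vF,
\end{equation}
where $F(\tau,v)$ is the velocity distribution and $D(\tau,v)$ is proportional to the spectral energy at phase velocity $v>0$. The case $\kappa=0$ is the collisionless theory.

The derivation of \eqref{eq:QL} from a kinetic equation has been an open problem since these works. The formal argument discards the coupling between different waves. In the absence of collisions this coupling acts on the time scale $\ep^{-1/3}$, long before saturation, and physicists disagree on whether it changes \eqref{eq:QL}. The rigorous diffusion limits known to us all concern a \emph{prescribed} field; see Section~\ref{sec:related}. Our main theorem justifies the self-consistent system in the presence of weak collisions.

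\begin{theorem}[Informal version]
There is an absolute constant $\delta>0$ with the following property. Suppose that $\vt^2\ll\nu\ll\vt$ and $\vt^{-1}\ll L\leq\ep^{-\delta}$. Then for every $\kappa>0$, and for arbitrary initial phases of the waves, the solution of \eqref{eq:VP} converges to the solution of \eqref{eq:QL} on every bounded interval of $\tau$.

In the further limits $\kappa\to0$ and $\tau\to\infty$, the distribution converges to the plateau.
\end{theorem}

Precise statements are Theorems~\ref{t.main} and \ref{t.plateau}. No smallness is imposed on $F$ or $D$, and both change by $O(1)$. The parameter $\nu$ does not appear in \eqref{eq:QL}, but the proof depends on it. Two mechanisms explain this.
\begin{enumerate}
\item (Enhanced dissipation) Transport and transverse collisions together damp the $k$-th mode of $f$, for $|k|\sim 1$, at the rate $(\nu\vt^2)^{1/3}\gg\nu$. This removes the filaments created by one wave before a second wave can turn them into an echo.
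\item (Uniform phase mixing) The response of the beam to a wave is completed by phase mixing at time $\vt^{-1}$, before dissipation is felt. The resonance therefore has the collisionless shape.
\end{enumerate}
Chaturvedi, Luk and Nguyen \cite{CLN} combined these two mechanisms to prove the stability of Maxwellians for the weakly collisional Vlasov--Poisson--Landau system. We use their method to follow an \emph{unstable} plasma through its nonlinear saturation.

\subsection{Idea of the proof}

\subsubsection{Hypocoercivity and commuting vector fields}
The linear flow $\rd_t+\vt u\rd_x-\nu\rd_uA(\rd_u+u)$ has no explicit kernel. Following \cite{CLN}, we obtain its decay from an energy with a mixed term, and we obtain phase mixing uniformly in $\nu$ by commuting with $\rd_u+\vt t\rd_x$.

\subsubsection{Energy and density estimates}
The free energy keeps the field of size $\sqrt\ep$ in $L^2$. An $L^2$ estimate controls one velocity derivative of $f$ in a time-integrated sense. A separate estimate for $\rho$ then bounds the field pointwise and shows that the cold plasma does not break. These bounds lose powers of $L$. This is harmless because each mode-coupling term gains a factor $\sqrt\ep$.

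\subsubsection{Averaging}
We test the equation against the resolvent of the linear flow. Up to a small error, this gives a closed system for the mean distribution and the wave amplitudes, in which each resonance has width $\vt$.

\subsubsection{Stability}
The comparison with \eqref{eq:QL} runs for a time of order one, so here no power of $L$ can be lost. The key observation is that one nonnegative kernel $P_k$ gives both the diffusion coefficient and the growth rate. By the Cauchy--Schwarz inequality, the quasilinear dissipation then controls the error in the growth rates. Only the moduli of the amplitudes enter, so no random phase hypothesis is needed.

\subsection{Related works}\label{sec:related}

\subsubsection{The physics literature}
The time scale $\ep^{-1/3}$ is Dupree's resonance broadening time \cite{Dupree}. Adam, Laval and Pesme \cite{ALP} argued that mode coupling invalidates the collisionless theory. For the ensuing debate, see \cite{BEEB,LP,LD}. That noise or collisions can restore quasilinear diffusion is an old idea; see \cite{RW,Catto}.

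\subsubsection{Diffusion limits}
Velocity diffusion in a given random field was established in various settings in \cite{KP,PV,EP,BB}. Bardos and Besse \cite{BB} also studied the self-consistent Vlasov--Poisson system in a weak turbulence scaling. They found that a nontrivial diffusion requires a lack of compactness in time, and they did not derive \eqref{eq:QL}. The Lenard--Balescu problem presents a similar difficulty \cite{DSR,BLB,DLB}. The use of a velocity diffusion of kinetic order to control filamentation also appears in \cite{DLB}. Our averaging step is a form of the perturbed test function method \cite{Evans}.

\subsubsection{Weak collisions and plasma echoes}
The suppression of echoes by weak collisions was proved by Bedrossian \cite{Bed} for Fokker--Planck collisions and in \cite{CLN} for Landau collisions. Optimal thresholds are studied by Zhao and Zi \cite{ZZ1,ZZ2}. The energy in Lemma~\ref{l.hypo} is of the type used in \cite{Villani,BW,BCZ}, and its combination with a vector field also appears in \cite{CZ}.

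\subsubsection{The quasilinear system}
The time-integrated form of \eqref{eq:QL} is classical \cite{DP,IR}. Huang and Gamba \cite{HG} constructed weak solutions in the collisionless case. Our proof of plateau formation is an instance of a known principle for contraction semigroups \cite{Pazy}.

\subsection{Discussions}
We point out three limitations.
\begin{enumerate}
\item The case $\nu=0$ remains open. Our theorem does not decide the debate on the collisionless theory.
\item Collisions act only on the beam, and they are far stronger in $u$ than in $v$. With isotropic collisions of size $\ep$, the dissipation time would be comparable to $\ep^{-1/3}$, and our argument would not apply.
\item The exponent $\delta$ is small and we do not optimize it. A heuristic comparison of time scales suggests that $\nu\vt^2\gg\ep$ is the natural condition. We do not prove this.
\end{enumerate}

\subsection{Outline of the paper}
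\begin{itemize}
\item \textbf{Sections~\ref{sec:notation}} and \textbf{\ref{sec:statement}} contain the notation and the precise results.
\item \textbf{Section~\ref{sec:QL}} solves \eqref{eq:QL}, and \textbf{Section~\ref{sec:linear}} treats the linear flow.
\item \textbf{Section~\ref{sec:energy}} proves the nonlinear energy and density estimates.
\item \textbf{Sections~\ref{sec:avg}} and \textbf{\ref{sec:stab}} carry out the averaging and the comparison with \eqref{eq:QL}.
\item \textbf{Section~\ref{sec:end}} completes the proof of Theorem~\ref{t.main}, and \textbf{Appendix~\ref{sec:app}} proves Theorem~\ref{t.plateau}.
\end{itemize}

\section{Notation}\label{sec:notation}

\subsection{Reformulation in Lagrangian variables}
Following Dawson \cite{Dawson}, write the trajectories of the cold electrons as $X(t,y)=y+q\xi(t,y)$, labelled so that $n(t,X)\rd_yX=1$. Then $\rd_t^2\xi=E(t,X)$. Define
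\[
m(t)=\fint\xi\,dy,\qquad B=m-\xi,\qquad \rd_xG=\rho-1,\qquad \fint G\,dx=0 .
\]
By \eqref{eq:Poisson}, $\rd_y\big[(E-\ep G)(t,X)\big]=\rd_yB$. Since $\fint B\,\rd_yX\,dy=0$, it follows that $(E-\ep G)(t,X)=B$.

From now on we translate $x$ by $qm(t)$ in $f$, $\rho$, $E$ and $G$, and keep the same names. In this frame $X=y-qB$. Set
\[
M(u)=(2\pi)^{-1/2}e^{-u^2/2},\quad f=hM,\quad \rd_u^*=u-\rd_u,\quad \cL=\rd_u^*A\rd_u,\quad \cD=\rd_v-\vt\rd_u^* .
\]
The system becomes
\begin{subequations}
\begin{gather}
\rd_th+(v+\vt u-q\dot m)\rd_xh+\nu\cL h-\kappa\ep\rd_v^2h=-E\cD h,\label{eq:h}\\
E\circ X=B+\ep G\circ X,\qquad \rd_t^2B+B=\ddot m-\ep G\circ X,\qquad \ddot m=\ep\fint G\circ X\,dy.\label{eq:B}
\end{gather}
\end{subequations}

\subsection{Notations}
\textbf{Wave amplitudes.} We write $\phi_k=\fint\phi\,e^{-ikx}dx$. Sums over $k$ run over $L^{-1}\mathbb Z\setminus\{0\}$. Let $a_k=e^{it}(B_k+i\rd_tB_k)/(2\sqrt\ep)$. Then
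\[
B=2\sqrt\ep\,\Re\sum_ka_ke^{i(ky-t)},\qquad 4\ep\|a\|_{\ell^2}^2=\|B\|^2+\|\rd_tB\|^2,
\]
and \eqref{eq:B} gives
\begin{equation}\label{eq:a}
\dot a_k=-\frac{\sqrt\ep}{2k}e^{it}\rho_k-\frac{i\sqrt\ep}2e^{it}(G\circ X-G)_k .
\end{equation}
We also regard $B$ as a function of $x$, by substituting $x$ for $y$.

\textbf{Norms.} The symbols $\|\cdot\|$ and $\la\cdot,\cdot\ra$ denote the $L^2$ norm and inner product for the measure $\frac{dx}{2\pi L}\,dv\,M\,du$, in whichever variables are present. Thus $\rd_u^*$ is the adjoint of $\rd_u$, and $\|\rd_u^*\phi\|^2=\|\rd_u\phi\|^2+\|\phi\|^2$. We write $(\phi,\psi)=\iint\phi\psi\,M\,du\,dv$ for the bilinear pairing, and $\la k\ra=(1+k^2)^{1/2}$. We split
\[
h=\bar h+g,\qquad \bar h(t,v)=\fint\!\!\int h\,M\,du\,dx .
\]

\textbf{Constants.} Constants in $\ls$ may depend on $A$, $\kappa$, $\tau_0$ and the profiles $F_0$, $D_0$ below. We write $Z=\cO(Z')$ if $|Z|\ls L^CZ'$ for an \emph{absolute} constant $C$.

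\section{Statement of the main theorems}\label{sec:statement}

Let $F_0$ be a probability density in the Schwartz class $\mathcal S(\R)$. Let $D_0\in C^\infty(\R)$ be positive on an interval $I=(v_1,v_2)$, with $0<v_1<v_2<\infty$, and zero elsewhere. For $\kappa>0$, let $(F,D)$ be the global solution of \eqref{eq:QL} with these data, given by Lemma~\ref{l.QL}. Define the predicted amplitudes
\[
\beta_k(\tau)=\Big(\frac{D(\tau,1/k)}{2\pi L|k|}\Big)^{1/2},\qquad\text{and the weights}\qquad \mu_k=\min\{|k|^3,1\}.
\]

\begin{theorem}\label{t.main}
There is an absolute constant $\delta>0$ such that the following holds. Fix $\kappa>0$ and $\tau_0>0$. Consider a sequence of positive parameters with
\begin{equation}\label{eq:regime}
\vt^2/\nu\to0,\qquad \nu/\vt\to0,\qquad \vt L\to\infty,\qquad L\leq\ep^{-\delta},
\end{equation}
and initial data with
\[
f(0)=F_0(v)M(u),\qquad m(0)=\dot m(0)=0,\qquad |a_k(0)|=\beta_k(0).
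\]
Then, far enough along the sequence, \eqref{eq:VP} has a smooth solution on $[0,\tau_0/\ep]$. Moreover, uniformly in the phases of $a_k(0)$:
\begin{enumerate}
\item (Quasilinear diffusion) $\displaystyle\sup_{\tau\leq\tau_0}\|h(\tau/\ep)-F(\tau)\|\to0$.
\item (Evolution of the spectrum) $\displaystyle\sup_{\tau\leq\tau_0}\sum_k\mu_k\big(|a_k(\tau/\ep)|-\beta_k(\tau)\big)^2\to0$.
\item (Form of the field) $\displaystyle\sup_{t\leq\tau_0/\ep}\ep^{-1/2}\Big\|E-2\sqrt\ep\,\Re\sum_ka_ke^{i(kx-t)}\Big\|_{L^\infty}\to0$.
\end{enumerate}
\end{theorem}

To describe the plateau, set $\fc(v)=\pi v^2$, $W_0=D_0/\fc$ and $\Psi(v)=\int_{v_1}^vF_0-W_0(v)$. Let $\widehat\Psi$ be the least concave majorant of $\Psi$ on $\bar I$. Define $F_\infty=\widehat\Psi'$ on $I$, and $F_\infty=F_0$ outside $I$. Thus $F_\infty$ is nonincreasing on $I$ and constant on each component of $\{\widehat\Psi>\Psi\}$. When the initial wave energy is negligible, this is the usual equal area rule.

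\begin{theorem}\label{t.plateau}
Let $F^\kappa$ denote the solution above, with its dependence on $\kappa$ displayed.
\begin{enumerate}
\item (Collisionless limit) If \eqref{eq:QL} with $\kappa=0$ has a solution with $F^0\in C^1([0,\tau_0];\mathcal S)$, then $F^\kappa\to F^0$ in $C([0,\tau_0];L^2)$ as $\kappa\to0$.
\item (Plateau formation) Without any further assumption,
\[
\lim_{\tau\to\infty}\limsup_{\kappa\to0}\|F^\kappa(\tau)-F_\infty\|=0 .
\]
\end{enumerate}
\end{theorem}

The two theorems together give a statement about \eqref{eq:VP} alone.

\begin{corollary}
For every $\eta>0$ there are $\tau_0,\kappa_0>0$ such that, for $0<\kappa\leq\kappa_0$, the solutions in Theorem~\ref{t.main} satisfy $\limsup\|h(\tau_0/\ep)-F_\infty\|\leq\eta$.
\end{corollary}

\begin{remark}[The parameters]
One admissible choice is $\nu=\vt^{3/2}$, $L=\vt^{-2}$ and $\ep=\vt^{2/\delta}$ with $\vt\to0$. The condition $\vt L\to\infty$ says that neighboring resonances overlap. By a diagonal argument, $\kappa$ may also tend to zero along the sequence, provided that it does so slowly enough.
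\end{remark}

\begin{remark}[Local theory]\label{r.local}
For fixed parameters, the standard iteration in weighted Sobolev spaces (compare \cite{Degond}) gives a unique local smooth solution with $f\geq0$. It persists as long as $\frac12\leq\rd_yX\leq2$ and $\int\|\rho\|_{L^\infty}dt<\infty$, since these bounds control $\rd_xE$. We therefore concentrate on a priori estimates.
\end{remark}

Until the appendix, we work under the hypotheses of Theorem~\ref{t.main}. We may assume that $L^{-2}\leq\vt^2\leq\nu\leq\vt\leq1$. We take $\delta$ so small that each of the finitely many quantities $\cO(\ep^c)$, $c>0$, that we meet tends to zero.

\section{The quasilinear system}\label{sec:QL}

Set $U=\int_0^\tau F$ and $W=D/\fc$. Integrating \eqref{eq:QL} in time gives
\begin{equation}\label{eq:U}
D=D_0e^{\fc\,\rd_vU},\qquad F-F_0=\rd_v\big(\kappa\rd_vU+b(v,\rd_vU)\big),\qquad b(v,p):=W_0(e^{\fc p}-1).
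\end{equation}
Note that $b(v,\rd_vU)=W-W_0$, and that $b$ is nondecreasing in $p$.

\begin{lemma}\label{l.QL}
For $\kappa>0$, the system \eqref{eq:QL} has a unique global smooth solution, with $F\in C^1([0,\infty);\mathcal S)$. It satisfies $0\leq F\leq\|F_0\|_{L^\infty}$ and $W\leq W_0+1$.
\end{lemma}

\begin{proof}
Given $F$, define $D$ by \eqref{eq:U} and solve the linear parabolic equation in \eqref{eq:QL}. For $j\geq2$ and short times, this map is a contraction on a ball of $C_\tau H^j\cap L^2_\tau H^{j+1}$, because $\|U\|_{L^\infty_\tau H^{j+1}}\leq\sqrt\tau\|F\|_{L^2_\tau H^{j+1}}$. It remains to prove a priori bounds.

The maximum principle gives the bounds on $F$, and $\int F=1$. By \eqref{eq:U},
\[
\big|\kappa\rd_vU+b(v,\rd_vU)\big|=\Big|\int_{-\infty}^v(F-F_0)\Big|\leq1 .
\]
The two terms on the left have the same sign. Hence $|\rd_vU|\leq1/\kappa$ and $W\leq W_0+1$. Expanding the derivative in \eqref{eq:U}, we find
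\begin{equation}\label{eq:elliptic}
(\kappa+D)\rd_v^2U=F-F_0-(\rd_vb)(v,\rd_vU).
\end{equation}
So $D$ is bounded in $W^{1,\infty}$, and the energy estimate for $\rd_vF$ bounds $F$ in $L^\infty_\tau H^1$ on bounded time intervals. If $F\in L^\infty_\tau H^j$ with $j\geq1$, then \eqref{eq:elliptic} gives $D\in L^\infty_\tau H^{j+1}$, and the energy estimate gives $F\in L^\infty_\tau H^{j+1}\cap L^2_\tau H^{j+2}$. Thus the solution is global and smooth.

Finally, $D$ vanishes outside $I$. Hence $F$ solves the heat equation with a smooth source supported in $\bar I$, and it stays in $\mathcal S$.
\end{proof}

\section{Linear transverse equation}\label{sec:linear}

For $\lambda>0$, let $T_\lambda=iu+\lambda\cL$, acting on $L^2(M\,du)$. For $k>0$ we have $ik\vt u+\nu\cL=k\vt T_\lambda$ with $\lambda=\nu/(k\vt)$. The case $k<0$ follows by complex conjugation. We shall use the commutator identity
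\begin{equation}\label{eq:comm}
[\rd_u,\cL]=\rd_u^*A'\rd_u+A\rd_u .
\end{equation}

\subsection{Enhanced dissipation}

\begin{lemma}\label{l.hypo}
Let $\omega=\min\{\lambda^{1/3},\lambda^{-1}\}$. Then $\|e^{-sT_\lambda}\|\ls e^{-c\omega s}$. Consequently,
\begin{equation}\label{eq:rate}
\|e^{-t(ik\vt u+\nu\cL)}\|\ls e^{-c\varpi_kt},\qquad \varpi_k:=\min\Big\{(\nu\vt^2k^2)^{1/3},\frac{\vt^2k^2}\nu\Big\}\gtrsim L^{-3}\la k\ra^{2/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta=e^{-sT_\lambda}\eta_0$ and $w=\rd_u\eta$. By \eqref{eq:comm},
\[
\rd_sw=-iuw-i\eta-\lambda\big(\cL w+\rd_u^*(A'w)+Aw\big).
\]
Since $A\geq1$, we obtain
\begin{align*}
\tfrac d{ds}\|\eta\|^2&\leq-2\lambda\|w\|^2,\\
\tfrac d{ds}\|w\|^2&\leq2\|\eta\|\|w\|-\lambda\|\rd_uw\|^2+C\lambda\|w\|^2,\\
\tfrac d{ds}\Re\la i\eta,w\ra&\leq-\|\eta\|^2+C\lambda\|w\|\big(\|\rd_uw\|+\|w\|+\|\eta\|\big).
\end{align*}
For a small constant $\theta>0$, set
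\[
\Phi=\|\eta\|^2+\theta\omega^2\|w\|^2+\theta\omega\Re\la i\eta,w\ra ,
\]
which is comparable to $\|\eta\|^2+\omega^2\|w\|^2$. We have $\omega\leq1$, $\omega^3\leq\lambda$ and $\omega\lambda\leq1$. Young's inequality therefore gives
\[
\tfrac d{ds}\Phi\leq-\tfrac12\theta\omega\|\eta\|^2-(2-C\theta)\lambda\|w\|^2\leq-c\omega\Phi .
\]
By the first differential inequality, there is $s_0\leq1/\omega$ with $\lambda\|w(s_0)\|^2\leq\omega\|\eta_0\|^2$. Then $\Phi(s_0)\ls\|\eta_0\|^2$, and the decay follows. The lower bound on $\varpi_k$ uses $|k|\geq L^{-1}$ and $L^{-2}\leq\vt^2\leq\nu\leq\vt$.
\end{proof}

\subsection{Phase mixing and vector field bounds}

Define $p_\lambda(z)=\Re\la(iz+T_\lambda)^{-1}1,1\ra$ for $z\in\R$.

\begin{lemma}\label{l.mix}
As $\lambda\to0$, we have $\sup_z\la z\ra^{3/2}|p_\lambda(z)-\pi M(z)|\to0$.
\end{lemma}

\begin{proof}
Let $\lambda\leq1$ and $\eta=e^{-sT_\lambda}1$. The vector field $Y=\rd_u+is$ commutes with $\rd_s+iu$ and with $\rd_u$. By \eqref{eq:comm}, for $j\leq2$,
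\[
[Y^j,\cL]=\sum_{l<j}\big(\rd_u^*\alpha_{jl}+\alpha_{jl}'\big)\rd_uY^l
\]
for some bounded functions $\alpha_{jl}$ and $\alpha'_{jl}$. Hence
\[
\tfrac d{ds}\|Y^j\eta\|^2+\lambda\|\rd_uY^j\eta\|^2\leq C\lambda\|Y^j\eta\|^2+C\lambda\sum_{l<j}\|\rd_uY^l\eta\|^2 .
\]
By induction on $j$, $\|Y^j\eta\|\ls1$ for $s\leq1/\lambda$. Write $is=Y-\rd_u$ and integrate by parts. This gives
\begin{equation}\label{eq:mix}
|\la\eta(s),\phi\ra|\ls\la s\ra^{-2}\sum_{j\leq2}\|(\rd_u^*)^j\phi\|
\end{equation}
for $s\leq1/\lambda$. For $s\geq1/\lambda$, Lemma~\ref{l.hypo} gives $\|\eta\|\ls e^{-cs^{2/3}}$, so \eqref{eq:mix} holds for all $s$.

Let $K(s)=\la\eta(s),1\ra$, so that $p_\lambda(z)=\Re\int_0^\infty e^{-izs}K(s)\,ds$. We have $K(0)=1$, $K'(0)=0$ and $K''=\la\eta,(T_\lambda^*)^21\ra$. By \eqref{eq:mix}, $|K|+|K''|\ls\la s\ra^{-2}$. Two integrations by parts in $s$ yield $|p_\lambda(z)|\ls\la z\ra^{-2}$, uniformly in $\lambda\leq1$.

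Duhamel's formula gives $\|\eta-e^{-isu}\|\ls\lambda\la s\ra^3$, so $K(s)\to e^{-s^2/2}$ pointwise. By dominated convergence, $p_\lambda\to\pi M$ uniformly in $z$. Together with the bound $\la z\ra^{-2}$, this proves the lemma.
\end{proof}

\subsection{Resolvent estimates}

For each $v$, define
\begin{gather*}
H_k=i(kv-1)+ik\vt u+\nu\cL,\qquad \psi_k=H_k^{-1}1,\\
r_k(v)=\int\psi_kM\,du,\qquad \tilde r_k(v)=\int u\psi_kM\,du,\qquad P_k=\Re r_k .
\end{gather*}
For $k>0$, scaling gives
\begin{equation}\label{eq:Pscale}
P_k(v)=\frac1{k\vt}\,p_\lambda\Big(\frac{v-1/k}\vt\Big),\qquad \lambda=\frac\nu{k\vt}.
\end{equation}

\begin{lemma}\label{l.res}
Uniformly in $k$, we have $\|\rd_u\psi_k\|+\sum_{j\leq2}\|\rd_v^j\psi_k\|=\cO(1)$. In particular, $r_k$ and $\tilde r_k$ are $\cO(1)$ in $H^2\subset W^{1,\infty}$. Moreover,
\begin{equation}\label{eq:P}
0\leq P_k(v)\leq\frac{\vt^2}\nu\frac{k^2}{(kv-1)^2},\qquad \int P_k\,dv=\frac\pi{|k|},\qquad |\tilde r_k|^2\leq\frac{P_k}\nu .
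\end{equation}
\end{lemma}

\begin{proof}
We have $\psi_k=\int_0^\infty e^{-i(kv-1)t}e^{-t(ik\vt u+\nu\cL)}1\,dt$. Plancherel's theorem and \eqref{eq:rate} give
\[
\|\rd_v^j\psi_k\|^2\ls|k|^{2j-1}\varpi_k^{-2j-1}=\cO(1)\qquad(j\leq2).
\]
Pairing $H_k\psi_k=1$ with $\psi_k$ at fixed $v$ gives
\[
P_k=\nu\int A|\rd_u\psi_k|^2M\,du\geq0 .
\]
Since $\tilde r_k=\int\rd_u\psi_k\,M\,du$, the last inequality in \eqref{eq:P} follows. Fourier inversion at $t=0$ gives $\int P_k\,dv=\pi/|k|$, and hence the bound on $\|\rd_u\psi_k\|$.

Finally, let $\zeta=kv-1\neq0$ and $\phi=\psi_k-(i\zeta)^{-1}$. Then $H_k\phi=-k\vt u/\zeta$ and $\rd_u\phi=\rd_u\psi_k$. Pairing with $\phi$ gives $P_k\leq|k\vt/\zeta|(P_k/\nu)^{1/2}$, which is the upper bound on $P_k$.
\end{proof}

For a sequence $a\in\ell^2$ and a function $\phi(v)$, define the broadened coefficients
\begin{equation}\label{eq:coeff}
\begin{gathered}
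\sD[a]=2\sum_k|a_k|^2P_k,\qquad \sC[a]=2\vt\sum_k|a_k|^2\Re\tilde r_k,\\
\Gamma_k[\phi]=\frac1{2k}\int(r_k\rd_v\phi-\vt\tilde r_k\phi)\,dv .
\end{gathered}
\end{equation}
Set also
\[
\gamma_k=\frac{\pi}{2k^2}\rd_vF(\tau,1/k),\qquad \gamma_k^*=\frac1{2k}\int P_k\,\rd_vF\,dv .
\]
By \eqref{eq:QL}, $\rd_\tau\beta_k=\gamma_k\beta_k$.

\begin{lemma}\label{l.cons}
Uniformly for $\tau\leq\tau_0$,
\begin{equation}\label{eq:cons}
\|\sD[\beta]-D\|_{L^\infty}+\sup_{1/k\in I}|\gamma_k^*-\gamma_k|\to0 .
\end{equation}
Moreover, for all $k$,
\begin{equation}\label{eq:allk}
|\gamma_k^*|\ls1,\qquad \int P_k|\rd_vF|^2\,dv\ls\mu_k+\vt^2/\nu .
\end{equation}
\end{lemma}

\begin{proof}
For $1/k\in I$, the parameter $\lambda=\nu/(k\vt)$ tends to zero uniformly. By \eqref{eq:Pscale},
\[
\gamma_k^*=\frac1{2k^2}\int p_\lambda(z)\,\rd_vF(1/k+\vt z)\,dz ,
\]
and Lemma~\ref{l.mix} gives $\gamma_k^*-\gamma_k\to0$. Next, with $z_k=(v-1/k)/\vt$,
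\[
\sD[\beta](v)=\frac1\pi\sum_{1/k\in I}D(v-\vt z_k)\,p_\lambda(z_k)\,\frac1{\vt Lk^2}.
\]
Consecutive points $z_k$ are at distance $(1+O(L^{-1}))/(\vt Lk^2)$, which tends to zero. By Lemma~\ref{l.mix}, replacing $p_\lambda$ by $\pi M$ changes the sum by $o(1)$. What remains is a Riemann sum for $\int D(v-\vt z)M(z)\,dz=D(v)+O(\vt)$. Its integrand has uniformly bounded variation, so \eqref{eq:cons} follows.

For $|k|\geq1$, \eqref{eq:allk} follows from $\int P_k=\pi/|k|$. Let $|k|\leq1$. Where $|kv-1|\geq\frac12$, we use $P_k\leq4k^2\vt^2/\nu$. Elsewhere $|v|\geq1/(2|k|)$, so $|\rd_vF|\ls k^2$, and we use $\int P_k=\pi/|k|$ again.
\end{proof}

\section{Nonlinear energy and density estimates}\label{sec:energy}

Let $T=\tau_0/\ep$. Averaging \eqref{eq:h} in $x$ and $u$ gives
\begin{equation}\label{eq:hbar}
\rd_t\bar h=\kappa\ep\rd_v^2\bar h-\rd_vJ,\qquad J=\fint\!\!\int Eg\,M\,du\,dx .
\end{equation}

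\begin{proposition}\label{p.apriori}
The solution exists on $[0,T]$ and satisfies
\begin{gather}
\sup_{[0,T]}\big(\|a\|_{\ell^2}^2+\|h\|^2\big)+\int_0^T\big(\nu\|\rd_uh\|^2+\ep\|\rd_vh\|^2\big)dt\ls1,\label{eq:A1}\\
\|h(t)\|^2\leq\|h(t')\|^2+C\vt^2/\nu\qquad(0\leq t'\leq t\leq T),\label{eq:A2}\\
\int_0^T\big(\|g\|^2+\|\rho-1\|_{L^\infty}^2\big)dt=\cO(1),\label{eq:A3}\\
\|B\|_{W^{1,\infty}}+\|E\|_{L^\infty}=\cO(\sqrt\ep),\qquad \|E-B\|_{L^\infty}+|\dot m|=\cO(\ep),\label{eq:A4}\\
\sup_{[0,T]}\|\la k\ra a\|_{\ell^2}+\int_0^T\big(\|\dot a\|_{\ell^2}+\|\rd_t\bar h\|_{H^{-1}}\big)dt=\cO(1).\label{eq:A5}
\end{gather}
\end{proposition}

\begin{proof}
Initially $\|B\|_{W^{1,\infty}}+\|\rd_y\rd_tB\|_{L^\infty}\ls\sqrt{\ep L}$. We work on an interval $[0,t_1]\subset[0,T]$ on which the solution is smooth and the bootstrap assumption
\begin{equation}\label{eq:boot}
\|B\|_{W^{1,\infty}}\leq\ep^{3/8}
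\end{equation}
holds. Then $\frac12\leq\rd_yX\leq2$. Set
\[
\Lambda=1+\ep^{-1/2}\sup_{[0,t_1]}\|B\|_{L^\infty},\qquad
\mathbb E=\sup_{[0,t_1]}\|h\|^2+\int_0^{t_1}\big(\nu\|\rd_uh\|^2+\ep\|\rd_vh\|^2\big)dt .
\]
We have $\Lambda\ls\ep^{-1/8}$. Conservation of mass gives $\|G\|_{L^\infty}\ls L$, so $\|E\|_{L^\infty}\ls\sqrt\ep\Lambda$.

\textbf{Free energy.} Let $j=\iint(v+\vt u)f\,dv\,du$. In the original frame, $\rd_tE+nV/q+\ep j$ does not depend on $x$. Hence
\[
\frac d{dt}\,\frac12\big(\|E\|^2+\|\rd_t\xi\|^2\big)=-\ep\fint Ej\,dx .
\]
Discarding the two nonpositive entropy production terms in \eqref{eq:f}, we also have
\[
\frac d{dt}\fint\!\!\iint f\log\frac f{M(v)M(u)}\,dv\,du\,dx\leq\fint Ej\,dx+\kappa\ep .
\]
This relative entropy is nonnegative. Adding $\ep$ times the second inequality to the first identity gives $\|E\|+\|\rd_t\xi\|\ls\sqrt\ep$. By \eqref{eq:B}, $\|B\|+\|\rd_tB\|\ls\sqrt\ep$, so $\|a\|_{\ell^2}\ls1$.

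\textbf{Fluctuation and density.} Let $\sigma=-E\cD h$. Since $\nu\geq\ep$ and $t_1\leq T$,
\[
\int_0^{t_1}\|\sigma\|^2dt\ls\ep\Lambda^2\int_0^{t_1}\big(\|\rd_vh\|^2+\|\rd_uh\|^2+\|h\|^2\big)dt\ls\Lambda^2\mathbb E .
\]
For $k\neq0$ we have $h_k(0)=0$. Therefore
\[
h_k(t)=\int_0^te^{ikq(m(t)-m(t'))}\,e^{-(t-t')(ikv-\kappa\ep\rd_v^2)}\,e^{-(t-t')(ik\vt u+\nu\cL)}\sigma_k(t')\,dt' .
\]
The first semigroup is a contraction on $L^2_v$, and the second satisfies \eqref{eq:rate}. By Young's inequality, $\|h_k\|_{L^2_tL^2}\ls L^3\|\sigma_k\|_{L^2_tL^2}$. The $x$-average of $g$ has zero mean in $u$, so the Gaussian Poincar\'e inequality bounds its norm by $\|\rd_uh\|$. Thus
\begin{equation}\label{eq:g}
\int_0^{t_1}\|g\|^2dt\ls L^6\Lambda^2\mathbb E .
\end{equation}
Let a hat denote the Fourier transform in $v$. Then
\[
\int e^{-t(ikv-\kappa\ep\rd_v^2)}\phi\,dv=e^{-\kappa\ep k^2t^3/3}\,\hat\phi(kt).
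\]
By \eqref{eq:rate} and the Cauchy--Schwarz inequality,
\[
|\rho_k(t)|^2\ls\frac1{\varpi_k}\int_0^t\big\|\hat\sigma_k\big(t',k(t-t'),\cdot\big)\big\|^2_{L^2(M\,du)}\,dt' .
\]
Integrating in $t$ and using Plancherel's theorem, we get $\|\rho_k\|_{L^2_t}^2\ls(|k|\varpi_k)^{-1}\|\sigma_k\|^2_{L^2_tL^2}$. Since $\sum_k(|k|\varpi_k)^{-1}=\cO(1)$, it follows that
\begin{equation}\label{eq:rho}
\int_0^{t_1}\|\rho-1\|_{L^\infty}^2dt=\cO(\Lambda^2\mathbb E).
\end{equation}

\textbf{Energy.} Pairing \eqref{eq:h} with $h$ gives
\[
\frac12\frac d{dt}\|h\|^2+\nu\|\sqrt A\,\rd_uh\|^2+\kappa\ep\|\rd_vh\|^2=\vt\la Eh,\rd_uh\ra .
\]
Now $\|Eh\|\leq\|E\|\|\bar h\|+\|E\|_{L^\infty}\|g\|$. Therefore
\begin{equation}\label{eq:energy}
\frac d{dt}\|h\|^2+\nu\|\rd_uh\|^2+2\kappa\ep\|\rd_vh\|^2\leq C\frac{\vt^2}\nu\,\ep\big(\|h\|^2+\Lambda^2\|g\|^2\big).
\end{equation}
By \eqref{eq:g}, the time integral of the right-hand side is at most
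\[
C\frac{\vt^2}\nu(1+\ep L^6\Lambda^4)\,\mathbb E\ls\frac{\vt^2}\nu\,\mathbb E .
\]
Since $\vt^2/\nu\to0$, we obtain $\mathbb E\ls1$. This proves \eqref{eq:A1} and \eqref{eq:A2} on $[0,t_1]$.

\textbf{Closing the bootstrap.} Differentiating \eqref{eq:B} in $y$ gives
\[
(\rd_t^2+1)\rd_yB=-\ep\big((\rho-1)\circ X\big)\,\rd_yX .
\]
By \eqref{eq:rho}, $\int_0^{t_1}\|\rho-1\|_{L^\infty}dt=\cO(\ep^{-1/2}\Lambda)$. Hence
\begin{equation}\label{eq:dB}
\|\rd_yB\|_{L^\infty}+\|\rd_y\rd_tB\|_{L^\infty}=\cO(\sqrt\ep\Lambda).
\end{equation}
As $B$ has zero mean, $\|B\|_{L^\infty}^2\ls L\|B\|\|\rd_yB\|=\cO(\ep\Lambda)$. So $\Lambda^2=\cO(\Lambda)$, that is, $\Lambda=\cO(1)$. This improves \eqref{eq:boot}. By Remark~\ref{r.local}, the solution and all of the above bounds extend to $[0,T]$. In particular, \eqref{eq:A3} holds.

\textbf{The remaining bounds.} Since $|X-y|\leq2|B|$, we have
\begin{equation}\label{eq:GX}
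\|E-B\|_{L^\infty}\ls\|\rd_yB\|_{L^\infty}\|B\|_{L^\infty}+\ep L,\qquad \|G\circ X-G\|_{L^\infty}\ls\|\rho-1\|_{L^\infty}\|B\|_{L^\infty}.
\end{equation}
Also $\ddot m=\ep\fint(G\circ X-G)\,dy$. With \eqref{eq:A3}, this gives \eqref{eq:A4}. The bound on $\la k\ra a$ follows from \eqref{eq:dB}. The bounds on $\dot a$ and $\rd_t\bar h$ follow from \eqref{eq:a}, \eqref{eq:hbar}, \eqref{eq:A1}, \eqref{eq:A3} and the Cauchy--Schwarz inequality in time.
\end{proof}

\section{The averaged equations}\label{sec:avg}

In the next statement, and in the sections that follow, $\bar h$ and $a$ are regarded as functions of $\tau=\ep t$.

\begin{proposition}\label{p.avg}
For $0\leq\tau\leq\tau_0$,
\begin{align*}
\bar h(\tau)&=F_0+\int_0^\tau\rd_v\big((\kappa+\sD[a])\rd_v\bar h-\sC[a]\bar h\big)\,d\tau'+e(\tau),\\
a_k(\tau)&=a_k(0)+\int_0^\tau\Gamma_k[\bar h]\,a_k\,d\tau'+e_k(\tau),
\end{align*}
where $\|e(\tau)\|_{H^{-3}}+\|(e_k(\tau))_k\|_{\ell^2}=\cO(\sqrt\ep)$.
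\end{proposition}

\begin{proof}
\textbf{The corrector identity.} Let $y_k=e^{it}h_k$. By \eqref{eq:h},
\begin{equation}\label{eq:y}
\rd_ty_k+H_ky_k=-\sqrt\ep\big(a_k+e^{2it}\overline{a_{-k}}\big)\cD\bar h+e^{it}R_k ,
\end{equation}
where $R=R^0+\rd_vR^1+\rd_u^*R^2+\rd_xR^3$ and
\[
R^0=(B-E)\cD\bar h,\qquad R^1=\kappa\ep\rd_vh-Eg,\qquad R^2=\vt Eg,\qquad R^3=q\dot m\,g .
\]
Proposition~\ref{p.apriori} gives $\int_0^T\|R^j\|^2dt=\cO(\ep)$, and hence $\int_0^T\|R^j\|\,dt=\cO(1)$.

Let $\phi(v)$ be real, with $\|\phi\|_{L^\infty}+\|\rd_v\phi\|_{H^1}\leq1$. The operator $H_k$ is symmetric for the bilinear pairing, so $(y_k,\phi)=(H_ky_k,\psi_k\phi)$. Since $\cD\bar h=\rd_v\bar h-\vt u\bar h$, \eqref{eq:y} yields
\begin{equation}\label{eq:corr}
(y_k,\phi)=-\sqrt\ep\,a_kQ_k-\sqrt\ep\,e^{2it}\overline{a_{-k}}\,Q_k-\rd_t(y_k,\psi_k\phi)+N_k ,
\end{equation}
where
\[
Q_k=\int(r_k\rd_v\bar h-\vt\tilde r_k\bar h)\phi\,dv,\qquad N_k=e^{it}(R_k,\psi_k\phi).
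\]
We move all derivatives onto $\psi_k\phi$ and apply Lemma~\ref{l.res}. Uniformly in $k$,
\begin{equation}\label{eq:QN}
Q_k=\cO(1),\qquad \rd_tQ_k=\cO(\|\rd_t\bar h\|_{H^{-1}}),\qquad (y_k,\psi_k\phi)=\cO(\|h_k\|),
\end{equation}
and
\begin{equation}\label{eq:N}
\int_0^T\|\la k\ra^{-1}N\|_{\ell^2}\,dt=\cO(1).
\end{equation}

\textbf{The amplitudes.} Take $\phi=1$, so that $(y_k,1)=e^{it}\rho_k$ and $Q_k=2k\Gamma_k[\bar h]$. Insert \eqref{eq:corr} in \eqref{eq:a} and integrate in time. The first term of \eqref{eq:corr} gives $\ep\int\Gamma_k[\bar h]a_k\,dt$. We bound the others in $\ell^2$, using $|k|^{-1}\leq L$.
\begin{itemize}
\item The second term gives $\frac\ep{2k}\int e^{2it}\overline{a_{-k}}Q_k\,dt$. After one integration by parts in $t$, it is $\cO(\ep)$ by \eqref{eq:A5} and \eqref{eq:QN}.
\item The third term integrates exactly, and contributes $\cO(\sqrt\ep)$ by \eqref{eq:QN}.
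\item The fourth term contributes $\cO(\sqrt\ep)$ by \eqref{eq:N}.
\item The last term of \eqref{eq:a} contributes $\cO(\sqrt\ep)$ by \eqref{eq:GX}, \eqref{eq:A3} and \eqref{eq:A4}.
\end{itemize}

\textbf{The flux.} By \eqref{eq:hbar},
\[
\int J\phi\,dv=2\sqrt\ep\,\Re\sum_k\overline{a_k}\,(y_k,\phi)+\fint(E-B)(g,\phi)\,dx .
\]
For $\|\phi\|_{H^2}\ls1$, the time integral of the last term is $\cO(\sqrt\ep)$, by \eqref{eq:A3} and \eqref{eq:A4}. Insert \eqref{eq:corr} in the sum. The first term gives
\[
-\ep\int\big(\sD[a]\rd_v\bar h-\sC[a]\bar h\big)\phi\,dv .
\]
For the second and third terms we integrate by parts in $t$ and use \eqref{eq:A5} and \eqref{eq:QN}. Their time integrals are $\cO(\ep)$ and $\cO(\sqrt\ep)$. The fourth term contributes $\cO(\sqrt\ep)$, by \eqref{eq:N} and the bound on $\la k\ra a$. Taking for $\phi$ the derivative of a function in the unit ball of $H^3$, we obtain the equation for $\bar h$.
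\end{proof}

\section{Stability of the quasilinear system}\label{sec:stab}

\subsection{Regularization}
The error $e$ is small only in $H^{-3}$, so we first smooth it. Let $\chi_\ell$ be a standard mollifier in $v$ at scale $\ell=\ep^{1/10}$. Set
\[
\tilde F=\chi_\ell*(\bar h-e),\qquad \tilde a_k=a_k-e_k .
\]

\begin{lemma}\label{l.reg}
We have $\|\tilde F\|+\|\tilde a\|_{\ell^2}\ls1$ and
\begin{equation}\label{eq:close}
\|\tilde F-\bar h\|_{L^2_\tau L^2}+\|\tilde F-\bar h\|_{L^\infty_\tau H^{-3}}+\|\tilde a-a\|_{L^\infty_\tau\ell^2}=\cO(\ep^{1/10}).
\end{equation}
Moreover,
\begin{equation}\label{eq:approx}
\rd_\tau\tilde F=\rd_v\big((\kappa+\sD[\tilde a])\rd_v\tilde F-\sC[\tilde a]\tilde F+\mathcal J\big),\qquad \rd_\tau\tilde a_k=\Gamma_k[\tilde F]\tilde a_k+\mathcal J_k,
\end{equation}
with $\|\mathcal J\|_{L^2_\tau L^2}+\|(\mathcal J_k)_k\|_{L^2_\tau\ell^2}=\cO(\ep^{1/10})$.
\end{lemma}

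\begin{proof}
By \eqref{eq:A1}, $\bar h$ is bounded in $L^\infty_\tau L^2\cap L^2_\tau H^1$. Also $\|\chi_\ell*e\|_{H^1}=\cO(\ell^{-4}\sqrt\ep)=\cO(\ell)$. The first two claims follow.

By Lemma~\ref{l.res}, the maps $a\mapsto\sD[a]$ and $a\mapsto\sC[a]$ are bounded and Lipschitz from bounded sets of $\ell^2$ to $W^{1,\infty}$, with constants $\cO(1)$. Likewise $\Gamma_k[\phi]=\cO(\|\phi\|)$. Now convolve the first equation of Proposition~\ref{p.avg} with $\chi_\ell$, and use
\[
\|\chi_\ell*(\sD\phi)-\sD\,\chi_\ell*\phi\|\ls\ell\,\|\rd_v\sD\|_{L^\infty}\|\phi\|
\]
with $\phi=\rd_v\bar h$, as well as the same inequality for $\sC$ with $\phi=\bar h$. Replacing $\chi_\ell*\bar h$ by $\tilde F$ and $a$ by $\tilde a$ costs $\cO(\ell)$ in $L^2_\tau L^2$. The equation for $\tilde a$ follows from \eqref{eq:close}.
\end{proof}

\subsection{The relative energy}
Set
\[
\Theta=\tilde F-F,\qquad d_k=|\tilde a_k|-\beta_k,\qquad \mathcal E=\|\Theta\|^2+\sum_k\mu_kd_k^2 .
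\]

\begin{proposition}\label{p.stab}
We have $\sup_{\tau\leq\tau_0}\mathcal E(\tau)\to0$.
\end{proposition}

\begin{proof}
Define the dissipation
\[
\mathcal F=\kappa\|\rd_v\Theta\|^2+\int\sD[\tilde a]\,|\rd_v\Theta|^2dv,\qquad\text{so that}\qquad \sum_k|\tilde a_k|^2\int P_k|\rd_v\Theta|^2dv\leq\mathcal F .
\]
We use repeatedly that $\|\tilde F\|$, $\|\tilde a\|_{\ell^2}$ and $\|\beta\|_{\ell^2}$ are $\ls1$. No constant in this proof depends on $L$.

\textbf{The distribution.} Subtracting \eqref{eq:QL} from \eqref{eq:approx} gives
\[
\frac12\frac d{d\tau}\|\Theta\|^2+\mathcal F=-\int\Big\{(\sD[\tilde a]-\sD[\beta])\rd_vF+(\sD[\beta]-D)\rd_vF-\sC[\tilde a]\tilde F+\mathcal J\Big\}\rd_v\Theta\,dv .
\]
Write $\sD[\tilde a]-\sD[\beta]=2\sum_kd_k(|\tilde a_k|+\beta_k)P_k$. By the Cauchy--Schwarz inequality, the first term is at most
\[
C\Big(\sum_kd_k^2\int P_k|\rd_vF|^2\Big)^{1/2}\Big(\int(\sD[\tilde a]+\sD[\beta])|\rd_v\Theta|^2\Big)^{1/2}\ls(\mathcal E+\vt^2/\nu)^{1/2}\mathcal F^{1/2}.
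\]
Here we used \eqref{eq:allk} and the bound $\sD[\beta]\ls1$ from \eqref{eq:cons}. The second term is $o(1)\mathcal F^{1/2}$, by \eqref{eq:cons}. By \eqref{eq:P}, the third term is at most
\[
\frac{2\vt}{\sqrt\nu}\sum_k|\tilde a_k|^2\int\sqrt{P_k}\,|\tilde F|\,|\rd_v\Theta|\,dv\ls\frac\vt{\sqrt\nu}\,\mathcal F^{1/2}.
\]
The fourth term is $\ls\|\mathcal J\|\mathcal F^{1/2}$.

\textbf{The amplitudes.} The function $|\tilde a_k|$ is absolutely continuous. Almost everywhere, $\rd_\tau|\tilde a_k|=\Re\Gamma_k[\tilde F]\,|\tilde a_k|+\mathcal J_k'$ with $|\mathcal J_k'|\leq|\mathcal J_k|$. Therefore
\[
\rd_\tau d_k=\gamma_k^*d_k+(\gamma_k^*-\gamma_k)\beta_k+\frac{|\tilde a_k|}{2k}\int P_k\,\rd_v\Theta\,dv-\frac{\vt|\tilde a_k|}{2k}\int\Re\tilde r_k\,\tilde F\,dv+\mathcal J_k' .
\]
By \eqref{eq:P}, the third and fourth terms are bounded respectively by
\[
C|k|^{-3/2}|\tilde a_k|\Big(\int P_k|\rd_v\Theta|^2\Big)^{1/2}\qquad\text{and}\qquad C|k|^{-3/2}|\tilde a_k|\,\frac\vt{\sqrt\nu}.
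\]
Multiply by $\mu_kd_k$ and sum. Since $\mu_k|k|^{-3/2}\leq\mu_k^{1/2}$, Lemma~\ref{l.cons} gives
\[
\frac d{d\tau}\sum_k\mu_kd_k^2\ls\mathcal E+\mathcal E^{1/2}\Big(o(1)+\mathcal F^{1/2}+\frac\vt{\sqrt\nu}+\|(\mathcal J_k)_k\|_{\ell^2}\Big).
\]

\textbf{Conclusion.} We add the two estimates and absorb $\mathcal F$ by Young's inequality. As $\vt^2/\nu\to0$,
\[
\frac{d\mathcal E}{d\tau}\ls\mathcal E+o(1)+\|\mathcal J\|^2+\|(\mathcal J_k)_k\|_{\ell^2}^2 .
\]
Initially $\mathcal E(0)=\|\chi_\ell*F_0-F_0\|^2\to0$. Gr\"onwall's inequality and Lemma~\ref{l.reg} complete the proof.
\end{proof}

\section{Putting everything together}\label{sec:end}

We can now prove Theorem~\ref{t.main}. None of the estimates above depends on the initial phases.
\begin{itemize}
\item Existence on $[0,\tau_0/\ep]$ and statement (3) are contained in Proposition~\ref{p.apriori}.
\item Statement (2) follows from Proposition~\ref{p.stab} and \eqref{eq:close}.
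\item For statement (1), note that $\int_0^{\tau_0}\|g\|^2d\tau=\cO(\ep)$ by \eqref{eq:A3}. Together with Proposition~\ref{p.stab} and \eqref{eq:close}, this gives $h\to F$ in $L^2_\tau L^2$ and $\bar h\to F$ in $L^\infty_\tau H^{-3}$. Write
\[
\|h-F\|^2=\|h\|^2-\|F\|^2-2\la\bar h-F,F\ra .
\]
The last term tends to zero uniformly in $\tau$. Fix $\eta>0$. If $\tau\geq\eta$, we average \eqref{eq:A2} over $\ep t'\in[\tau-\eta,\tau]$. If $\tau\leq\eta$, we use \eqref{eq:A2} with $t'=0$. Since $\|F\|^2$ is Lipschitz in $\tau$, in both cases $\|h\|^2\leq\|F\|^2+C\eta+o(1)$, uniformly in $\tau$. As $\eta$ is arbitrary, (1) follows. \qed
\end{itemize}

\appendix
\section{The collisionless limit and the plateau}\label{sec:app}

We prove Theorem~\ref{t.plateau}. In this appendix $0<\kappa\leq1$, and constants do not depend on $\kappa$. We use the notation of Section~\ref{sec:QL} and the identity
\begin{equation}\label{eq:L2QL}
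\frac12\frac d{d\tau}\|F^\kappa\|^2=-\int(\kappa+D^\kappa)|\rd_vF^\kappa|^2dv .
\end{equation}

\begin{proof}[Proof of (1)]
Since $\rd_\tau U=F$ and $b$ is nondecreasing in $p$, \eqref{eq:U} gives
\[
\frac12\frac d{d\tau}\|U^\kappa-U^0\|^2\leq-\kappa\int\rd_vU^\kappa\,\rd_v(U^\kappa-U^0)\,dv\leq\frac\kappa4\|\rd_vU^0\|^2 .
\]
Hence $U^\kappa\to U^0$ in $C_\tau L^2$. By Lemma~\ref{l.QL}, $D^\kappa$ is uniformly bounded. So \eqref{eq:L2QL} bounds $\rd_\tau F^\kappa$ in $L^2_\tau H^{-1}$. Therefore $F^\kappa=\rd_\tau U^\kappa$ converges to $F^0$ in $C_\tau H^{-1}$.

The function $w=\rd_vF^\kappa$ solves $\rd_\tau w=\rd_v^2((\kappa+D^\kappa)w)$, so its $L^1$ norm does not increase. Thus $F^\kappa$ is bounded in $BV\cap L^1\cap L^\infty\subset H^{1/4}$. Interpolation gives convergence in $C_\tau L^2$.
\end{proof}

\begin{proof}[Proof of (2)]
\textbf{The plateau as a projection.} Let
\[
\mathcal K=\{F_0+\rd_v(W-W_0):\ W\in H^1_0(I),\ W\geq0\},
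\]
with $W$ extended by zero. The function $F_\infty$ belongs to $\mathcal K$, with $W_\infty=\widehat\Psi-\Psi$. The measure $\widehat\Psi''$ is nonpositive on $I$ and is supported in $\{W_\infty=0\}$. So for $Z=F_0+\rd_v(W-W_0)\in\mathcal K$,
\begin{equation}\label{eq:proj}
\la Z-F_\infty,F_\infty\ra=-\int_I(W-W_\infty)\,\widehat\Psi''=-\int_IW\,\widehat\Psi''\geq0 .
\end{equation}

\textbf{An upper bound.} Take $Z\in\mathcal K$ with $W\in C_c^\infty(I)$. Such elements are dense in $\mathcal K$. Pair \eqref{eq:U} with $F^\kappa=\rd_\tau U^\kappa$ and integrate in time. With $\mathcal B(v,p)=\int_0^pb(v,p')\,dp'$, we get
\[
\int_0^\tau\|F^\kappa\|^2d\tau'\leq\la F_0,U^\kappa\ra-\int\mathcal B(v,\rd_vU^\kappa)\,dv .
\]
Young's inequality for the exponential function gives, on $I$,
\[
\mathcal B(v,p)\geq(W-W_0)p-\fc^{-1}\big(W\log(W/W_0)-W+W_0\big).
\]
The last term has a finite integral $C_Z$. Hence
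\[
\int_0^\tau\|F^\kappa\|^2d\tau'\leq\la Z,U^\kappa\ra+C_Z\leq\frac12\int_0^\tau\big(\|Z\|^2+\|F^\kappa\|^2\big)d\tau'+C_Z .
\]
By \eqref{eq:L2QL}, $\|F^\kappa\|$ does not increase. We conclude that
\begin{equation}\label{eq:upper}
\|F^\kappa(\tau)\|^2\leq\|Z\|^2+2C_Z/\tau .
\end{equation}

\textbf{The limit.} Fix $\tau$. Every sequence $\kappa\to0$ has a subsequence along which $F^\kappa(\tau)$ and $W^\kappa(\tau)$ converge weakly in $L^2$, to limits $F_*$ and $W_*$. Here $W_*\geq0$ is supported in $\bar I$. Since $U^\kappa(\tau)$ is bounded in $L^2$, \eqref{eq:U} gives $F_*=F_0+\rd_v(W_*-W_0)$. So $W_*\in H_0^1(I)$ and $F_*\in\mathcal K$. By \eqref{eq:proj} and \eqref{eq:upper},
\[
\limsup_{\kappa\to0}\|F^\kappa(\tau)-F_\infty\|^2\leq\|Z\|^2-\|F_\infty\|^2+2C_Z/\tau .
\]
We let $\tau\to\infty$, and then $Z\to F_\infty$.
\end{proof}

\end{document}
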